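# Bellman–Ford is optimal among tropical circuits and nearly optimal among monotone circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every (min,+) circuit for the shortest $s$–$t$ path problem on $n$ vertices has $\Omega(n^3)$ gates. This matches the Bellman–Ford algorithm and answers a question of Jukna. We also show that monotone Boolean circuits need $\Omega(n^3/\log^3 n)$ gates for $s$–$t$ connectivity and $n^3/\mathrm{polylog}\,n$ gates for graph connectivity. Finally, we show that removing the loops from a cyclic monotone circuit can require a nearly quadratic increase in size.

## 1. Introduction

A *tropical circuit* has variables and real constants as inputs, and fan-in-two gates $\min$ and $+$. It is the standard model of pure dynamic programming. A *monotone circuit* has Boolean variables and constants as inputs, and fan-in-two gates OR and AND. Circuits are acyclic unless stated otherwise. There is one variable for each edge of a graph.

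The Bellman–Ford recurrence gives circuits of size $O(n^3)$ for shortest $s$–$t$ path, $s$–$t$ connectivity and connectivity. Jukna [9, 10] asked whether cubic size is necessary.

### Previous results

To my knowledge, the best size lower bound for each of these three problems was the trivial $\Omega(n^2)$. Stronger bounds concern other problems or other models.

- Cubic bounds are known for the all-pairs problems, through matrix multiplication (Kerr [13], Paterson [17]). These problems have $\Theta(n^2)$ outputs.
- Jukna and Schnitger [11] proved optimality results for Bellman–Ford on shortest walks with exactly $k$ edges.
- Eppstein [5] proved that non-adaptive sequences of edge relaxations need $(1/6-o(1))n^3$ steps, and $\Omega(mn/\log n)$ steps on some graphs with $m$ edges. Frisk et al. [6] give tight bounds for relaxation algorithms over stable semirings. Relaxation sequences are circuits of a very special form.
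- Monotone *depth* lower bounds are due to Karchmer and Wigderson [12] and Goldmann and Håstad [7].
- Rivest [19] showed that loops can shrink a monotone circuit by a factor tending to $3/2$. Unrolling the least fixed point shows that the saving is at most quadratic.

### New results

**Theorem 1.** Every tropical circuit computing the $s$–$t$ distance in $K_n$ for all nonnegative integer weights has $\Omega(n^3)$ addition gates.

**Theorem 2.** Every monotone circuit for undirected $s$–$t$ connectivity on $n$ vertices has $\Omega(n^3/\log^3 n)$ AND gates.

**Theorem 3.** Every monotone circuit deciding whether an $n$-vertex graph is connected has $\Omega(n^3/\log^{24}n)$ AND gates.

**Theorem 4.** For infinitely many $m$ there is a graph $H$ with $m$ edges such that $s$–$t$ connectivity in subgraphs of $H$ has a cyclic monotone circuit of size $O(m)$, under least-fixed-point semantics, while every acyclic monotone circuit for it has $\Omega(m^2/\log^{20}m)$ AND gates.

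Theorems 1 and 2 imply their directed versions, by identifying $x_{uv}$ with $x_{vu}$. Theorem 1 is tight up to a constant factor. Theorems 2–4 have the optimal exponent but leave polylogarithmic gaps. In particular, I do not prove an exact $\Omega(n^3)$ bound for Boolean circuits.

Theorem 4 also has a consequence for the fusion method. Cavalar and Oliveira [4] show that its cover complexity $\rho$ equals the cyclic AND complexity, and that the acyclic AND complexity lies between $\rho$ and $\rho^2$. Theorem 4 shows that the exponent 2 cannot be lowered.

### The idea and related work

Reachability is defined by a logic program with loops:
$$R_s\leftarrow\text{true},\qquad R_v\leftarrow\bigvee_u (R_u\wedge x_{uv}).\tag{1}$$
Martin [15] analyses logic programs through *contextual hypotheses*. A marked occurrence in a rule body is weakened by disjoining hypotheses to it. The hypotheses act at marked occurrences only, and they must not be refuted.

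Our weakening of an arbitrary circuit resembles this operation. Each input of each AND gate receives its own hypotheses, and a hypothesis is admitted if a random cut almost never refutes it. After this weakening, a gate depends on only $O(1)$ vertices, on average, of a large random vertex set. The circuit then behaves like a fixed schedule for gluing subpaths at marked vertices, and such a schedule must be long. For tropical circuits no weakening is needed, because a path forces both the true and the false values of the relevant gates.

No theorem of [15] is used. In circuit terms, the weakening is an instance of Razborov's approximation method [18], with a closure operation in the style of [1, 3]. Paths and cuts are the test inputs of [12]. Lemma 5 extends Eppstein's argument of waiting for every second edge [5]. Lemma 6 is a coupling in the style of McDiarmid [16]. Lemma 8(a) is a form of decision-list compression [14], and Lemma 8(b) plays the role of a robust sunflower bound [2].

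All these lemmas are proved below. Beyond elementary probability, we use only Harris's inequality [8]: under a product measure, the probability of an intersection of decreasing events is at least the product of their probabilities.

**Conventions.** Logarithms are binary and $n$ is large. A *$p$-random* subset contains each element independently with probability $p$. For partial maps, $\gamma\subseteq\delta$ means that $\delta$ extends $\gamma$, and $|\gamma|$ is the size of the domain. For $y\in\{0,1\}^V$, the graph $G_y$ has an edge $uv$ exactly when $y_u=y_v$.

## 2. Assembling a path

A word $v_1\dots v_J$ labels the inner positions of a path with positions $0,\dots,J+1$. Edge $j$ joins positions $j$ and $j+1$, for $0\le j\le J$. The *boundary* $\partial Z$ of a set $Z$ of edges consists of the inner positions incident with exactly one edge of $Z$.

Let $B_1,\dots,B_N$ be sets of letters. Position $j$ is *marked at step $\tau$* if $v_j\in B_\tau$. The two end positions are always marked.

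Let $\mathcal Z_0$ consist of the sets with at most one edge. Obtain $\mathcal Z_\tau$ from $\mathcal Z_{\tau-1}$ by adding all subsets of $Z'\cup Z''$, whenever $Z',Z''\in\mathcal Z_{\tau-1}$ and all of $\partial Z'\cup\partial Z''$ is marked at step $\tau$. The sequence $(B_\tau)$ *assembles* the word if $\mathcal Z_N$ contains the set of all edges. Additional marks can only enlarge these families.

**Lemma 5.** Let $|W|=m\ge4$ and $L=\lfloor m/4\rfloor$. If $B_1,\dots,B_N\subseteq W$ assemble every word of $2L$ distinct letters of $W$, then
$$\sum_\tau|B_\tau|^3\ge m^3/2304 .$$

*Proof.* For $1\le i\le L$, call edge $2i-1$ *slot $i$*. Its ends are positions $2i-1$ and $2i$.

We define a process in which all slots are initially open. Deleting the open slots cuts the path into pieces. At step $\tau$, an open slot is

- *exposed* if one of its two adjacent pieces contains a marked position other than the slot's own ends;
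- *hit* if it is exposed and both of its ends are marked.

At the end of the step we simultaneously close every hit slot, together with its nearest open slot on each side.

*Claim. If slot $i$ is open after step $\tau$, no member of $\mathcal Z_\tau$ contains both slot $i$ and an adjacent edge.*

This holds for $\tau=0$. Suppose that it first fails at step $\tau$, through a union $Z'\cup Z''$. By induction one of the two sets, say $Z'$, contains slot $i$ and neither adjacent edge. So both ends of the slot are marked.

The set $Z''$ contains an adjacent edge but not slot $i$. Follow its maximal run of consecutive edges away from the slot. By induction this run contains no open slot. Its far end is therefore a marked position in a piece adjacent to slot $i$. So the slot is hit and gets closed, a contradiction. This proves the claim.

Every word under consideration is assembled, so all slots are eventually closed. Each hit closes at most three slots. Hence at least $L/3$ slots are hit.

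Give each slot a list. Whenever the slot is exposed at a step $\tau$, append all ordered pairs of distinct elements of $B_\tau$, in a fixed order. With $b=|B_\tau|$, at most $2b+2$ slots are exposed at that step, and $(2b+2)b(b-1)\le2b^3$. So the lists have total length at most $2\sum_\tau|B_\tau|^3$.

Now choose the word uniformly at random. Fix $i$ and condition on all letters except $v_{2i-1},v_{2i}$. Consider the *blank process*, in which these two positions are never marked. It is determined by the conditioning.

While slot $i$ is open, its two ends can affect only whether it or one of its nearest open slots is hit. Any such hit closes slot $i$, and removing marks creates no hits. So the two processes have the same open slots for as long as slot $i$ is open in the real process. Exposure of slot $i$ does not depend on its own ends. Therefore its real list is a prefix of its blank list.

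If slot $i$ is hit, the pair $(v_{2i-1},v_{2i})$ is on its list. This pair is uniform among at least $m^2/4$ possibilities. Thus
$$\Pr[\text{slot } i\text{ is hit and its list has length at most }m^2/24]\le 1/6 .$$
In expectation, at least $L/3-L/6$ lists are longer than $m^2/24$. Hence $2\sum_\tau|B_\tau|^3\ge Lm^2/144$. Since $L\ge m/8$, the lemma follows. ∎

## 3. A comparison lemma

**Lemma 6.** Let $\mathcal G$ be a family of partial maps from a finite set $U$ to a finite set $\Lambda$. Let $\lambda\in\Lambda^U$ be uniform.

(a) If $W\subseteq U$ is $p$-random with $p\le1/|\Lambda|$, then
$$\Pr[\exists\gamma\in\mathcal G:\operatorname{dom}\gamma\subseteq W]\le\Pr[\exists\gamma\in\mathcal G:\gamma\subseteq\lambda].$$

(b) If $\Lambda=\{0,1\}$, $r$ is a positive integer and $M\subseteq U$ is $\frac1{2r}$-random, then
$$\Pr[\nexists\gamma\in\mathcal G:\operatorname{dom}\gamma\subseteq M]\ge\Pr[\nexists\gamma\in\mathcal G:\gamma\subseteq\lambda]^{1/r}.$$

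*Proof.* (a) For one element $u$ at a time, replace the requirement "$u\in W$" by "$\lambda(u)=\gamma(u)$" in every $\gamma$ whose domain contains $u$. Fix the randomness at all other elements. If some $\gamma$ not involving $u$ meets its requirements, nothing changes. If no $\gamma$ meets its requirements away from $u$, nothing changes either. Otherwise the probability goes from $p$ to at least $1/|\Lambda|$.

(b) The union of $r$ independent copies of $M$ is $p$-random with $p\le1/2$. If the union contains no domain, then no copy does. Apply (a). ∎

## 4. Tropical circuits

Let $f:\{0,1\}^U\to\{0,1\}$ and $W\subseteq U$. Call $v\in W$ a *pivot* if some assignment to a subset of $W\setminus\{v\}$ turns $f$ into $y_v$ or $1-y_v$, as a function of all remaining variables. Write $\operatorname{Piv}(f,W)$ for the set of pivots.

**Lemma 7.** If $W$ is $\frac1{27}$-random, then $\mathbb E\,|\operatorname{Piv}(f,W)|^3\le1$ for every $f$.

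*Proof.* Take $\Lambda=\{0,1,*\}^3$. A partial map $\gamma$ into $\Lambda$ describes three restrictions $\gamma_1,\gamma_2,\gamma_3$, where $*$ leaves a variable free.

For $\mathbf u=(u_1,u_2,u_3)\in U^3$, let $\mathcal G_{\mathbf u}$ consist of those $\gamma$ such that, for each $i$, we have $\gamma_i(u_i)=*$ and $\gamma_i$ turns $f$ into a literal of $u_i$. If all three $u_i$ are pivots, some member of $\mathcal G_{\mathbf u}$ has domain $W$. By Lemma 6(a), the probability of this is at most the probability that $\lambda$ extends a member of $\mathcal G_{\mathbf u}$.

In the latter event, $\lambda_i$ itself turns $f$ into a literal of $u_i$, so $\lambda$ determines $\mathbf u$. These events are therefore disjoint. Summing over $\mathbf u$ proves the lemma. ∎

For $s$–$t$ problems we put $U=V\setminus\{s,t\}$ and fix $y_s=1$, $y_t=0$. Then $G_y$ has no $s$–$t$ path.

Given a path $P=s,v_1,\dots,v_J,t$, let $\alpha_j$ assign 1 to $v_1,\dots,v_j$ and 0 to $v_{j+1},\dots,v_J$. If $y\supseteq\alpha_j$, then $G_y$ contains every edge of $P$ except edge $j$. The assignments $\alpha_{j-1}$ and $\alpha_j$ differ only at $v_j$.

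**Proof of Theorem 1.** A *parse tree* of a gate is obtained by unfolding the circuit below it, keeping one child of each min node and both children of each addition node. The gate computes the minimum, over its parse trees, of the sum of the leaves. The parse trees of the output have three standard properties.

1. The constants in each tree have a nonnegative sum $c$. To see this, set all weights to 0.
2. The edges occurring in each tree contain an $s$–$t$ path. Otherwise, give them weight 0 and give all other edges a weight above $c$. The circuit's output would be too small.
3. For each $s$–$t$ path $P$, some tree contains each edge of $P$ exactly once and no other edge. To see this, give weight 1 to the edges of $P$ and weight $|P|+1$ to the others. Take a minimizing tree and apply properties 1 and 2.

For a gate or input $g$, let $f_g(y)=1$ if some parse tree of $g$ uses only edges of $G_y$. Number the $N$ addition gates in topological order. If gate $\tau$ has inputs $g',g''$, put
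$$B_\tau=\operatorname{Piv}(f_{g'},W)\cup\operatorname{Piv}(f_{g''},W).$$

Let $P$ be a path with inner vertices in $W$, and take its tree from property 3. Consider a node of this tree labelled $g$, and let $Z$ be the set of edges below it. We claim that for every $y\supseteq\alpha_j$,
$$f_g(y)=1\iff j\notin Z.\tag{2}$$
If $j\notin Z$, the subtree at this node witnesses $f_g(y)=1$. If $j\in Z$ and $f_g(y)=1$, replace the subtree by a witnessing one. This removes the only occurrence of edge $j$. The result is an output tree using only edges of $G_y$, contrary to property 2.

By (2), $j\in\partial Z$ implies $v_j\in\operatorname{Piv}(f_g,W)$. Induction up the tree now shows that the edge set at any node labelled by addition gate $\tau$ belongs to $\mathcal Z_\tau$. So $(B_\tau)$ assembles $v_1\dots v_J$.

Lemma 5 gives $\sum_\tau|B_\tau|^3\ge(|W|^3-27)/2304$ for every $W$, where the subtraction covers the case $|W|<4$. Take $W$ to be $\frac1{27}$-random. Lemma 7 and the inequality $(a+b)^3\le4(a^3+b^3)$ give $\mathbb E|B_\tau|^3\le8$. By Jensen's inequality,
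$$8N\ge\frac{((n-2)/27)^3-27}{2304}.\qquad∎$$

## 5. Contextual hypotheses

Fix positive integers $k,r$. A *term* is a partial map $C$ from $U$ to a label set $\Lambda$, with $|C|\le k$. An assignment $y\in\{0,1\}^U$ *satisfies* $C$ if $y\supseteq\beta\circ C$ for some admissible $\beta:\Lambda\to\{0,1\}$. We use two kinds of terms.

- *Literal terms:* $\Lambda=\{0,1\}$, and only the identity is admissible.
- *Equality terms:* $\Lambda=\{1,\dots,k\}$, and every $\beta$ is admissible. Such a term says that $y$ is constant on each label class.

Write $y\models\mathcal F$ if $y$ satisfies some member of the family $\mathcal F$. A member is *minimal* if no proper restriction of it is a member. From now on $y$ is uniform, and
$$K=16r(|\Lambda|+1)^3 .$$

**Lemma 8.** For either kind of term, every family $\mathcal F$ is contained in a family $\mathcal F^*$ with the following properties.

(a) $\Pr[y\models\mathcal F^*\text{ and }y\not\models\mathcal F]\le4^k2^{-r/2}$.

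(b) $\sum K^{-|T|}\le1$. The sum is over ordered triples $(C_1,C_2,C_3)$ of minimal members of $\mathcal F^*$, with repetitions allowed, and $T$ is the union of their domains.

(c) Every term that implies $\mathcal F^*$ belongs to $\mathcal F^*$.

*Proof.* Start with $\mathcal F$. Add a term $C$ to the current family $\mathcal F'$ whenever
$$\Pr[y\not\models\mathcal F'\mid y\supseteq\beta\circ C]\le2^{-r}\quad\text{for all admissible }\beta .$$
The added terms are the hypotheses. Let $\mathcal F^*$ be the family obtained when no new term can be added. Property (c) is immediate.

*(a)* List all assignments $\beta\circ C$ as $\gamma_1,\gamma_2,\dots$. Take first those from $\mathcal F$, then those from the hypotheses in order of addition. Put
$$\pi_i=\Pr[y\text{ extends no earlier }\gamma_j\mid y\supseteq\gamma_i].$$
Entries that come from hypotheses have $\pi_i\le2^{-r}$.

Let $\rho$ assign uniform bits to a $\frac14$-random subset of $U$. It extends $\gamma_i$ with probability $8^{-|\gamma_i|}$. Condition on this event. Apply Lemma 6(b), with parameter 2, to the earlier assignments consistent with $\gamma_i$, restricted to $U\setminus\operatorname{dom}\gamma_i$. It shows that $\rho$ extends no earlier entry with probability at least $\sqrt{\pi_i}$.

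The events "$\gamma_i$ is the first entry that $\rho$ extends" are disjoint. Hence $\sum_i8^{-|\gamma_i|}\sqrt{\pi_i}\le1$. The probability in (a) equals
$$\sum_{i\text{ from hypotheses}}2^{-|\gamma_i|}\pi_i\le4^k2^{-r/2}\sum_i8^{-|\gamma_i|}\sqrt{\pi_i}\le4^k2^{-r/2}.$$

*(b)* Let $M\subseteq U$ be $\frac1{2r}$-random, and give its elements independent uniform labels from $(\Lambda\cup\{*\})^3$. Let $\rho_i$ be the partial map formed by the non-$*$ entries in coordinate $i$. For each triple we define an event of probability at least $K^{-|T|}$, and show that these events are disjoint.

Fix a triple, an index $i$ and $v\in\operatorname{dom}C_i$. The term $C_i-v$, obtained by deleting $v$, is not in $\mathcal F^*$ and cannot be added. So for some admissible $\beta$, the assignment $\delta=\beta\circ(C_i-v)$ satisfies
$$\Pr[y\not\models\mathcal F^*\mid y\supseteq\delta]>2^{-r}.$$
Let $\mathcal G_{i,v}$ consist of the partial assignments $\gamma$ on $U\setminus T$ such that $\gamma\cup\delta$ implies $\mathcal F^*$. A uniform assignment on $U\setminus T$ extends none of them with probability greater than $2^{-r}$.

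Let $A_{i,v}$ be the event that $M\setminus T$ contains the domain of no member of $\mathcal G_{i,v}$. It is decreasing, and Lemma 6(b) gives $\Pr[A_{i,v}]\ge1/2$. There are at most $3|T|$ such events. By Harris's inequality they all hold with probability at least $8^{-|T|}$.

Independently, with probability $(2r(|\Lambda|+1)^3)^{-|T|}$, we have $T\subseteq M$ and $\rho_i|_T=C_i$ for all $i$. The event of the triple is the intersection of this event with all the $A_{i,v}$. It has probability at least $K^{-|T|}$.

Suppose that it occurs, and let $C'\in\mathcal F^*$ with $C'\subseteq\rho_i$. Assume that $C'$ omits some $v\in\operatorname{dom}C_i$. Take the $\beta$ and $\delta$ chosen for $(i,v)$, and put $\gamma=\beta\circ\rho_i|_{U\setminus T}$. Then $\gamma\cup\delta\supseteq\beta\circ C'$. So $\gamma\in\mathcal G_{i,v}$, contrary to $A_{i,v}$.

Thus $C_i$ is the least member of $\mathcal F^*$ contained in $\rho_i$. The maps $\rho_1,\rho_2,\rho_3$ therefore determine the triple, and the events are disjoint. ∎

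### Attaching hypotheses to a circuit

Consider a monotone circuit on the edges of an $n$-vertex graph, with $N$ AND gates. For all our bounds we may assume $N\le n^3$.

Number the AND gates topologically and write gate $\tau$ as $h'_\tau\wedge h''_\tau$. Each of these $2N$ inputs, and the output, is an OR of variables, constants and earlier AND gates. Call these $2N+1$ disjunctions *contexts*. Set
$$k=8\lceil\log n\rceil,\qquad r=8k .$$

We define a family $\mathcal F_h$ for each context $h$, in topological order. Let $\hat h(y)$ be the value of $h$ when

- each variable $x_{uv}$ is read as "$y_u=y_v$";
- each AND gate $h'\wedge h''$ is read as "$y\models\mathcal F_{h'}$ and $y\models\mathcal F_{h''}$".

Let $\mathcal F_h$ be the result of applying Lemma 8 to the family of all terms that imply $\hat h$.

**Lemma 9.** If the circuit accepts $G_y$ with probability less than $2^{-k-1}$, then the family of the output context is empty.

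*Proof.* The exceptional events of Lemma 8(a) have total probability at most $(2n^3+1)2^{-2k}\le2^{-k-1}$. Outside them, induction shows that $y\models\mathcal F_h$ implies $h(G_y)=1$. So the output family is satisfied with probability less than $2^{-k}$. But any single term is satisfied with probability at least $2^{-k}$. ∎

Next suppose that a random experiment declares some terms *local*. Let $B_h$ be the union of the domains of the local minimal members of $\mathcal F_h$. Put $B_\tau=B_{h'_\tau}\cup B_{h''_\tau}$.

**Lemma 10.** Suppose that any three minimal members of any $\mathcal F_h$, not necessarily distinct, are all local with probability at most $(3K)^{-|T|}$, where $T$ is the union of their domains. Then, with probability at least $1/2-o(1)$, both of the following hold.

(i) Every local minimal member of every $\mathcal F_h$ has size at most $k/2$.

(ii) $\sum_\tau|B_\tau|^3\le16N$.

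*Proof.* Apply Lemma 8(b) to the triples $(C,C,C)$. It shows that (i) fails at a given context with probability at most $3^{-k/2}\le n^{-4}$. There are only $O(n^3)$ contexts.

Since $j^3\le3^j$ for all integers $j\ge0$, Lemma 8(b) also gives
$$\mathbb E|B_h|^3\le\sum_{\text{triples}}|T|^3(3K)^{-|T|}\le1 .$$
So $\mathbb E|B_\tau|^3\le8$. By Markov's inequality, (ii) fails with probability at most $1/2$. ∎

## 6. Monotone circuits for $s$–$t$ connectivity

**Proposition 11.** There is $p=\Theta(1/\log n)$ with the following property. Let $H$ be a graph on $n$ vertices, and let a monotone circuit with $N\le n^3$ AND gates compute $s$–$t$ connectivity in subgraphs of $H$. Let $W\subseteq V\setminus\{s,t\}$ be $p$-random. With probability at least $1/2-o(1)$, there are sets $B_1,\dots,B_N\subseteq W$ such that

- $\sum_\tau|B_\tau|^3\le16N$;
- $(B_\tau)$ assembles $v_1\dots v_J$ whenever $s,v_1,\dots,v_J,t$ is a path of $H$ with inner vertices in $W$.

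*Proof.* Use literal terms on $U=V\setminus\{s,t\}$, with $y_s=1$ and $y_t=0$. Put $p=1/(3K)$, and call a term local if its domain lies in $W$. Lemma 10 applies. Fix $W$ satisfying (i) and (ii), and fix a path $P$ as in the statement. For each context $h$, put
$$Z_h=\{j:\alpha_j\text{ extends no member of }\mathcal F_h\}.$$

If $j\in\partial Z_h$, then one of $\alpha_{j-1},\alpha_j$ extends a minimal member that the other does not extend. This member is local and involves $v_j$. Hence $v_j\in B_h$.

We claim that $Z_h\in\mathcal Z_\tau$ whenever $h$ is true on $P$ and uses only AND gates of index at most $\tau$. Argue by induction, and choose a disjunct of $h$ that is true on $P$.

- If it is the constant 1, then $Z_h=\emptyset$.
- If it is edge $e$ of $P$, then each $\alpha_j$ with $j\ne e$ makes the two ends of $e$ equal. Its restriction to those ends is a term implying $\hat h$. So $Z_h\subseteq\{e\}$.
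- Suppose it is the AND gate $h'\wedge h''$, of index $\sigma\le\tau$. Then $Z_{h'},Z_{h''}\in\mathcal Z_{\sigma-1}$, and their boundaries are marked at step $\sigma$. If $j\notin Z_{h'}\cup Z_{h''}$, then $\alpha_j$ extends a local minimal member of each of the two families. By (i), the union of these members has size at most $k$. It implies $\hat h$, so $j\notin Z_h$. Thus $Z_h\subseteq Z_{h'}\cup Z_{h''}$, and $Z_h\in\mathcal Z_\sigma$.

This proves the claim. The circuit rejects every $G_y$, so its output family is empty by Lemma 9. At the output, $Z_h$ is therefore the set of all edges. The output is true on $P$, so this set belongs to $\mathcal Z_N$. ∎

**Proof of Theorem 2.** Apply Proposition 11 to $K_n$. By Chernoff's bound we may also require $|W|\ge p(n-2)/2$. Lemma 5 gives
$$16N\ge|W|^3/2304=\Omega(n^3/\log^3n).\qquad∎$$

## 7. Graph connectivity

**Proof of Theorem 3.** Use equality terms on $U=V$, so that $K=O(\log^4n)$. The graph $G_y$ is connected with probability $2^{1-n}$. By Lemma 9 the output family is empty. We show that a small circuit would have a nonempty output family.

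Put $D=27K^2=O(\log^8n)$. Place each vertex independently and uniformly into one of the blocks $W_1,\dots,W_D$. Call a term local if any two vertices with the same label have block indices differing by at most 1.

A minimal member of $\mathcal F_h$ has no singleton label class. Indeed, deleting such a class gives an equivalent term, which belongs to $\mathcal F_h$ by Lemma 8(c).

Given three minimal members, join two vertices of $T$ if they share a label in one of the three. This graph has no isolated vertices, so it contains a forest with at least $|T|/2$ edges. Exposing block indices along the forest shows that all three terms are local with probability at most
$$(3/D)^{|T|/2}=(3K)^{-|T|}.$$
By Lemma 10 and Chernoff's bound, we can fix blocks satisfying (i) and (ii), each of size at least $n/(2D)$.

Suppose that $16N<(n/2D)^3/2304$. By Lemma 5, each block $W_d$ has a word $w_d$ of at most $|W_d|/2$ distinct letters that $(B_\tau\cap W_d)_\tau$ does not assemble. Order each block so that $w_d$ appears consecutively, with another vertex of the block on each side. Concatenate the blocks in order to get a Hamiltonian path $P$.

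Let $I_d$ be the set of edges of $P$ incident with letters of $w_d$, and let $\mathcal Z^d_\tau$ be the families of Section 2 for this word. For a term $C$, let $Z(C)$ be the set of edges of $P$ that lie between two equally labelled vertices. The boundary of $Z(C)$ lies in $\operatorname{dom}C$.

Call $C$ *$\tau$-good* if $Z(C)\cap I_d\in\mathcal Z^d_\tau$ for all $d$. Restrictions of $\tau$-good terms are $\tau$-good. Every good term is local: otherwise $Z(C)$ would contain some $I_d$ entirely, and $w_d$ would be assembled.

We claim that $\mathcal F_h$ has a $\tau$-good member whenever $h$ is true on $P$ and uses only AND gates of index at most $\tau$. Again argue by induction and choose a true disjunct. For the constant 1, take the empty term. For an edge of $P$, take a term giving its two ends the same label.

For an AND gate $h'\wedge h''$ of index $\sigma\le\tau$, take $(\sigma-1)$-good minimal members $C'\in\mathcal F_{h'}$ and $C''\in\mathcal F_{h''}$. They are local, so each has size at most $k/2$ and domain inside $B_\sigma$. Form a term $C$ on the union of their domains by merging overlapping label classes. It implies $\hat h$, so it belongs to $\mathcal F_h$.

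A chain of equalities joining two vertices must cross every edge between them. Hence $Z(C)\subseteq Z(C')\cup Z(C'')$, and $C$ is $\sigma$-good. This proves the claim.

The circuit accepts $P$, so the output family is nonempty, a contradiction. Therefore $N=\Omega(n^3/D^3)=\Omega(n^3/\log^{24}n)$. ∎

## 8. The cost of removing loops

We need a sparse analogue of Lemma 5. Let $\ell$ be large and $Q=2^\ell$. A *shift word* $w_1\dots w_Q$ consists of the consecutive length-$\ell$ windows of a binary string of length $Q+\ell-1$. It is *regular* if no letter occurs more than $\ell^2$ times.

**Lemma 12.** If $B_1,\dots,B_N\subseteq\{0,1\}^\ell$ assemble every regular shift word, then
$$S:=\sum_\tau|B_\tau|^2=\Omega(Q^2/\ell^4).$$

*Proof.* We may assume $S\le Q^2/\ell^4$. Choose the binary string uniformly. Windows in one residue class modulo $\ell$ are independent. The probability that some letter occurs at least $\ell$ times in some class is at most $Q\ell/\ell!=o(1)$. So the word is regular with probability $1-o(1)$.

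Choose $L=\lfloor Q/(3\ell+1)\rfloor$ disjoint *zones*, each of $3\ell+1$ consecutive inner positions. The *centre* of a zone consists of its middle $\ell+1$ positions and the $\ell$ edges between them. Windows in the centre share no bit with windows outside the zone.

A zone is *lucky* if, at some step, two of its positions at distance at least $\ell$ are both marked. This has probability at most $(3\ell+1)^2S/Q^2=o(1)$. Lucky zones start closed, and all others start open. At each step, an open zone is

- *exposed* if there is a marked position outside it with no open zone strictly between the two;
- *hit* if it is exposed and its centre has a marked position.

Close every hit zone together with its nearest open zone on each side.

We claim that no member of $\mathcal Z_\tau$ contains all central edges of a zone that is open after step $\tau$. Consider a first failure, through a union $Z'\cup Z''$. Any centre of a zone open before this step that is covered by the union is covered by neither set alone. It therefore has a marked position.

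Take the maximal run of $Z'\cup Z''$ through the offending centre. Its ends are marked and at distance at least $\ell$. The zone is not lucky, so one end lies outside it. If no open zone lies strictly between, that end exposes the zone. Otherwise the nearest such open zone is covered by the run, and a marked position in its centre exposes the offending zone. Either way the zone is hit, which proves the claim.

For a regular word all zones must close, so $\#\text{lucky}+3\cdot\#\text{hit}\ge L$.

Whenever a zone is exposed at step $\tau$, append the elements of $B_\tau$ to its list. Each marked inner position exposes at most two zones, and each end position at most one. For a regular word, the total list length is therefore at most
$$\sum_\tau(2\ell^2|B_\tau|+2)|B_\tau|\le4\ell^2S .$$

Fix a zone and condition on all windows outside it. This determines the blank process, in which the zone starts open and its positions are never marked. While the zone is open, its marks affect only itself and its nearest open zones, and a hit on any of these closes it. As in Lemma 5, its real list is a prefix of its blank list.

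Each of its $\ell+1$ central windows is still uniform. So the probability that the zone is hit with a list of length at most $Q/(6(\ell+1))$ is at most $1/6$. Taking the expected total list length on the event that the word is regular gives
$$4\ell^2S\ge\Big(\frac13-\frac16-o(1)\Big)\frac{LQ}{6(\ell+1)} .$$
Hence $S=\Omega(Q^2/\ell^4)$. ∎

**Proof of Theorem 4.** The vertices of $H$ are $s$, $t$ and all pairs $(w,c)$ with $w\in\{0,1\}^\ell$ and $1\le c\le\ell^4$. Join $s$ and $t$ to all pairs. Join distinct pairs $(w,c)$ and $(w',c')$ when the last $\ell-1$ bits of $w$ are the first $\ell-1$ bits of $w'$. Then $m=\Theta(Q\ell^8)$, and program (1) is a cyclic circuit of size $O(m)$.

Apply Proposition 11 to an acyclic circuit with $N$ AND gates. Here $p=\Theta(1/\ell)$. By Chernoff's bound, we may also require that $W$ contains at least $\ell^2$ copies of every $w$. Every regular shift word then lifts to an $s$–$t$ path through $W$, using distinct copies for repeated letters.

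Project each $B_\tau$ to its first coordinate. This only adds marks and does not increase the size of any set. So the projected sets assemble every regular shift word. Lemma 12 gives
$$16N\ge\sum_\tau|B_\tau|^3\ge\sum_\tau|B_\tau|^2=\Omega(Q^2/\ell^4)=\Omega(m^2/\log^{20}m).\qquad∎$$
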